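\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\sH}{\mathsf H}
\newcommand{\sC}{\mathsf C}
\newcommand{\sM}{\mathsf M}
\newcommand{\sV}{\mathsf V}
\newcommand{\sD}{\mathsf D}
\newcommand{\sW}{\mathsf W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Attractors and the Rokhlin property]{Attractors without fixed points and the Rokhlin property for closed manifolds}
\author{Claude}
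\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the even-dimensional spheres are the only closed connected topological manifolds whose group of homeomorphisms isotopic to the identity has a dense conjugacy class. This is the converse of a theorem of Glasner and Weiss. The main step is a fixed point theorem: on a simply connected manifold other than a sphere there is an open set of homeomorphisms for which every attractor that carries a suitable homology class, and whose Betti numbers obey a prescribed bound, contains a fixed point.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection{Introduction}

This paper concerns the existence of a homeomorphism of a manifold that approximates all the others after suitable changes of coordinates. Throughout, $M$ is a closed connected topological manifold of dimension $n\geq 1$. We denote by $\Homeo(M)$ its group of homeomorphisms, with the topology of uniform convergence, and by $\Homeo_0(M)$ the component of the identity.

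\begin{definition}
A topological group has the \emph{Rokhlin property} if it contains a dense conjugacy class.
\end{definition}

Glasner and Weiss \cite{GW} established this property for the homeomorphism groups of the Cantor set and the Hilbert cube, and for $\Homeo_0(S^n)$ with $n$ even. Their theorem leaves open the problem of finding the other closed manifolds for which it holds. Odd-dimensional spheres are excluded because they have homeomorphisms without fixed points that are isotopic to the identity (see \cite[Section~11]{V}), and the same reason excludes all smooth manifolds with zero Euler characteristic. Lanier and Vlamis \cite{LV} proved that $S^2$ is the only example among closed surfaces. As they point out, for surfaces of positive genus this also follows from the work of Bowden, Hensel, Mann, Militon and Webb \cite{BHMMW}. We are not aware of a published classification in higher dimensions. See \cite{GW2,KR} for the general theory of the Rokhlin property.

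We solve the problem in all dimensions.

\begin{maintheorem}
The group $\Homeo_0(M)$ has the Rokhlin property if and only if $M$ is homeomorphic to a sphere of even dimension. For every other $M$ there are two non-empty open subsets of $\Homeo_0(M)$ such that no element of the first is topologically conjugate to an element of the second.
\end{maintheorem}

The ``if'' part is \cite[Theorem~3.4]{GW}. Among the consequences of the Main Theorem are the following:
\begin{itemize}
\item The full group $\Homeo(M)$ never has the Rokhlin property.
\item It has the virtual Rokhlin property only for even-dimensional spheres.
\item The zero-one law for dynamical properties holds in $\Homeo_0(M)$ only for even-dimensional spheres.
\end{itemize}

The difficulty lies in simply connected manifolds with non-zero Euler characteristic, such as $S^4\times S^4$ or the quaternionic projective plane. As in \cite{LV}, we look for two incompatible open conditions. One is the existence of an attractor that has no fixed points, has bounded Betti numbers and carries the homology of $M$ below the top degree. The other is proximity to a model homeomorphism. The model drags a sink along a complicated loop in a handlebody of large genus, and does the same to a source in reversed time. A homologically essential attractor must follow one of these motions. We show that it then acquires more homology than the bound allows, unless it contains a fixed point.

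\subsection{Preliminaries}

\subsubsection{Attractors}
A \emph{trapping region} of $h\in\Homeo(M)$ is a compact set $W$ with $h(W)\subset\Int W$. We allow $W=\emptyset$ and $W=M$. Its \emph{attractor} is $K=\bigcap_{m\geq0}h^m(W)$ and its \emph{basin} is the open set $U=\bigcup_{m\geq0}h^{-m}(W)$. The set $M\setminus U$ is an attractor of $h^{-1}$ with basin $M\setminus K$. Finite unions and intersections of trapping regions are trapping regions. General references are \cite{AHK,Co}.

\subsubsection{Continuation}
Fix a trapping region $W$ for an attractor $A$ of $f$ with basin $\cA$. If $h$ is close to $f$, then $W$ determines an attractor of $h$, the \emph{continuation} of $A$. Inclusions among finitely many attractors persist, and we shall use two further standard facts.
\begin{enumerate}
\item[(C1)] Given a neighborhood $G$ of $A$ and a compact set $P\subset\cA$, for $h$ close to $f$ the continuation lies in $G$ and its basin contains $P$.
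\item[(C2)] Let $A^-\subset A$ be attractors of $f$ with basins $\cA^-\subset\cA$. For $h$ close to $f$, the homology of the pair of continued basins is isomorphic to $H_*(\cA,\cA^-)$, compatibly with the inclusions of finitely many prescribed compact pairs.
\end{enumerate}
For (C2), note that the two groups are the direct limits of $H_*(W,W^-)$ under $f_*$ and $h_*$, where $W^-\subset W$ are trapping regions, and that $f$ and $h$ are homotopic on this pair. This is the continuation property of the Conley index \cite{Co,FR}.

\subsubsection{Topological manifolds}
We need the following results.
\begin{enumerate}
\item[(T1)] $\Homeo_0(M)$ is open in $\Homeo(M)$ and consists of the homeomorphisms isotopic to the identity \cite{EK}. For spheres it has index two \cite{KS,FQ}.
\item[(T2)] A closed simply connected manifold with the homology of a sphere is homeomorphic to a sphere \cite{Ne,Fr,MT}.
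\item[(T3)] A closed simply connected $5$-manifold is smoothable \cite{KS}. A connected $4$-manifold is smoothable in the complement of a point \cite[Section~8.2]{FQ}.
\item[(T4)] If $n\geq6$, then $M$ has a topological Morse function. If moreover $M$ is $(k-1)$-connected and $k\leq n-3$, it has a handle decomposition with one $0$-handle and no handles of index $1,\dots,k-1$ \cite[Essay~III]{KS}, \cite{Wa}.
\item[(T5)] A closed simply connected $4$-manifold is the union of a ball with $2$-handles attached and a compact contractible manifold, glued along their boundaries \cite[Theorem~1.5 and its proof]{Fr}.
\end{enumerate}

\subsubsection{Algebraic topology}
Unless we say otherwise, coefficients are taken in a field $\mathbb Z_p$. We write $H_*$ and $H^*$ for singular homology and cohomology and $\check H^*$ for \v Cech cohomology. Dimensions and ranks are summed over all degrees. To \emph{cut} a chain along a bicollared hypersurface means to subdivide it and apply excision. To \emph{intersect} it with a cooriented submanifold, or with another chain, means to take the cap product with a dual cochain supported in a thin neighborhood.

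Ruiz del Portal and S\'anchez-Gabites \cite[Theorem~1]{RS} proved that, for an attractor $K$ with basin $U$, the restriction $H^*(U)\to\check H^*(K)$ is an isomorphism of finite-dimensional spaces.

\subsection{Outline of the paper}

Section~\ref{sec:pairs} introduces the homology groups with which we measure a basin. In Section~\ref{sec:free} we construct homologically essential attractors without fixed points (Proposition~\ref{prop:free}). Section~\ref{sec:app} contains the applications of the Main Theorem. The model homeomorphism is built in Section~\ref{sec:model}. In Section~\ref{sec:rep} we associate two integers $d$ and $d'$ with each attractor of a homeomorphism near the model. In Section~\ref{sec:count} we show that both vanish if the attractor has no fixed points and its Betti numbers are bounded (Corollary~\ref{cor:vanish}), and we deduce the fixed point theorem (Theorem~\ref{thm:fixed}). The Main Theorem is proved in Section~\ref{sec:proof}.

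\section{Homology with coefficients in a pair of basins}\label{sec:pairs}

We shall need to reverse time, and for this reason we work with pairs of basins instead of single ones.

\begin{definition}
A \emph{basin pair} of $h$ is the pair $(U,U_0)$ formed by the basins of two attractors $K\supset K_0$. Its \emph{dual} is the basin pair $(M\setminus K_0,M\setminus K)$ of $h^{-1}$.
\end{definition}

The dual of the dual is the original pair. Fix a basin pair, and let $Y$ be a subset of $M$ or of a covering of an open subset of $M$. Let $\sC(Y)$ be the relative singular chain complex of the preimages of $U$ and $U_0$ in $Y$. For $Y'\subset Y$ put
\[
\sH(Y,Y')=H_*\bigl(\sC(Y)/\sC(Y')\bigr),\qquad \sH(Y)=\sH(Y,\emptyset).
\]
These groups have the usual exact sequences and excision property. Since $U$ and $U_0$ are invariant, $h$ and its lifts induce homomorphisms between them. An ordinary class $u\in H^*(Y,Y')$ defines a cap product $u\cap{}\colon\sH(Y,Y')\to\sH(Y)$. If $Y''\subset Y'\subset Y$, $u\in H^*(Y',Y'')$ and $e\in\sH(Y,Y')$, then
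\begin{equation}\label{eq:leibniz}
\delta u\cap e=\pm\,u\cap\partial e\quad\text{in }\sH(Y).
\end{equation}

The first assertion of the next lemma is a relative form of the finiteness theorem of \cite{RS}.

\begin{lemma}\label{lem:finite}
Let $A^-\subset A$ be attractors of $h$ with basins $\cA^-\subset\cA$. Then $\sH(\cA,\cA^-)$ is finite-dimensional. If $G$ and $G'$ are open sets with $A\subset G\cup G'\subset\cA$ and $A^-\subset G'\subset\cA^-$, then $\sH(G,G\cap G')\to\sH(\cA,\cA^-)$ is surjective.
\end{lemma}

\begin{proof}
The sets $U\cap\cA$ and $(U\cap\cA^-)\cup(U_0\cap\cA)$ are the basins of trapping regions $W\supset W^-$. Hence $\sH(\cA,\cA^-)$ is the direct limit of $H_*(W,W^-)$ under $h_*$. The map $h$ takes the compact pair $(W,W^-)$ into the pair of open manifolds $(\Int W,\Int W^-)$, so it factors up to homotopy through a finite polyhedral pair. Thus $h_*$ has finite rank and the limit is finite-dimensional.

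A high iterate of $h$ carries representatives of a basis into $(G\cup G',G')$, and they still represent a basis. Excision gives the second assertion.
\end{proof}

\section{Attractors without fixed points}\label{sec:free}

The following proposition provides the first of our two open conditions.

\begin{proposition}\label{prop:free}
Suppose that $M$ is simply connected and $n\geq4$. There are $g\in\Homeo_0(M)$ and a compact $n$-manifold $L\subset M$ such that $L$ is a trapping region of $g$ without fixed points and $H_q(L)\to H_q(M)$ is surjective for $q<n$.
\end{proposition}

\begin{proof}
The manifold $L$ will contain the complement of finitely many disjoint coordinate balls, which gives the surjectivity. We use balls and regular neighborhoods of figures eight, whose Euler characteristics are $1$ and $-1$.

Let $n=4$ or $5$. By (T3) there is a compact connected smooth $n$-manifold in $M$ that contains the complement of a coordinate ball. By removing pieces of the two kinds from a second ball we obtain a connected manifold $L$ with non-empty boundary and $\chi(L)=0$. By Hopf's theorem, $L$ has a non-vanishing vector field pointing inwards along $\partial L$. Extend it with support near $L$, and let $g$ be its time-$t$ map for a small $t>0$.

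Let $n\geq6$ and let $\Phi$ be a topological Morse function. Around the critical points choose disjoint charts $\R^n$ in which $\Phi$ decreases along a hyperbolic linear field $v$. In the unit ball of each chart take a piece $R$ whose Euler characteristic is the index of the zero of $v$. By Hopf's theorem we can modify $v$ in this ball so that it points out of $R$ along $\partial R$ and vanishes only in $\Int R$. Cut the field off outside the ball of radius $3$, and let $g_0$ be the time-$t$ map of these fields for a small $t>0$.

Away from the critical points $\Phi$ is locally a coordinate function. Hence there are finitely many local pushes, supported outside the balls of radius $2$, such that each push decreases $\Phi$ at every point that it moves, and every point outside the balls of radius $3$ is moved by one of them. Let $g$ be $g_0$ followed by these pushes. On the balls of radius $3/2$ we have $g=g_0$, and elsewhere $g$ strictly decreases $\Phi$. Therefore we can take for $L$ the complement of the interiors of the pieces $R$.
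\end{proof}

\section{Applications of the Main Theorem}\label{sec:app}

Following \cite{LV}, a group has the \emph{virtual Rokhlin property} if some open subgroup of finite index has the Rokhlin property.

\begin{corollary}
An open subgroup $G$ of $\Homeo(M)$ has the Rokhlin property if and only if $M$ is an even-dimensional sphere and $G=\Homeo_0(M)$. In particular, $\Homeo(M)$ never has the Rokhlin property, and it has the virtual Rokhlin property exactly when $M$ is an even-dimensional sphere.
\end{corollary}

\begin{proof}
By (T1), $\Homeo_0(M)$ is an open normal subgroup of $G$. A group with a dense conjugacy class has no proper open normal subgroups. The result follows from the Main Theorem and (T1).
\end{proof}

\begin{corollary}
The manifold $M$ is an even-dimensional sphere if and only if every conjugation-invariant subset of $\Homeo_0(M)$ with the Baire property is meager or comeager.
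\end{corollary}

\begin{proof}
For even-dimensional spheres this is the topological zero-one law for actions with a dense orbit. For other manifolds, the conjugates of the two open sets in the Main Theorem form disjoint non-empty invariant open sets.
\end{proof}

\section{The model homeomorphism}\label{sec:model}

In this section and the next two, $M$ is simply connected and is not homeomorphic to a sphere. We fix an integer $\beta\geq0$ and put
\[
r=6\beta+7,\qquad \ell=10n.
\]

\subsection{Vertical coordinates}

Let $k$ be the least positive integer with $H_k(M;\mathbb Z)\neq0$, and choose $p$ with $H_k(M;\mathbb Z_p)\neq0$. By (T2) and Poincar\'e duality, $2\leq k\leq n/2$. In particular $n\geq4$.

The manifold $M$ contains a ball $D_+$ with a $k$-handle attached whose core represents a non-zero class $\sigma\in H_k(M)$. This follows from (T4) if $n\geq6$ and from (T5) if $n=4$. If $n=5$, use (T3) and take a tubular neighborhood of an embedded $2$-sphere.

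Put $E=S^{k-1}\times D^{n-k}$. The handle is the union of a ball $D_-$ and a product $E\times[-1,1]$, where $E\times\{\pm1\}$ lies in $S_\pm=\partial D_\pm$. With radial coordinates in the balls,
\[
D_-=\{x_-\}\cup\bigl(S_-\times(-\infty,-1]\bigr),\qquad
D_+=\{x_+\}\cup\bigl(S_+\times[1,\infty)\bigr).
\]
Thus $E\times\R\subset M$. We call the last coordinate $y$ the \emph{height}, and put $y(x_\pm)=\pm\infty$. If $\Gamma=S^{k-1}\times\{0\}\subset E$, the sphere $(\Gamma\times\R)\cup\{x_\pm\}$ represents $\sigma$.

Fix a smooth closed $(n-1)$-disk $E_0\subset\Int E\setminus\Gamma$. We start with a flow that moves points down the vertical lines. It has unit speed on $\{|y|\geq2\}$ and near $(\Gamma\cup E_0)\times\R$, and it is stationary outside a compact subset of the interior of $D_-\cup(E\times\R)\cup D_+$. Put $B=\{y\leq-\ell\}$ and $B'=\{y\geq\ell\}$.

\subsection{Plugs and towers}

Let $\Delta\subset E_0$ be a disk with coordinates $(\xi,\eta)\in\R^j\times\R^{n-1-j}$. To insert a \emph{plug of type $j$} in a box $\Delta\times[c,c+1]$ is to replace the vertical field by
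\[
\bigl(\rho\,\xi,\;-\rho\,\eta,\;-1+\rho\,(1+v(y))\bigr).
\]
Here $v=-1$ outside a compact interval $J\subset(c,c+1)$. It has exactly two zeros, is positive between them, and is linear with slope $\pm1$ near them. The function $0\leq\rho\leq1$ is supported in the interior of the box and equals $1$ near $\{0\}\times J$.

The field has two hyperbolic zeros $a$ and $b$, with unstable dimensions $j$ and $j+1$. The function $|\xi|^2-|\eta|^2$ never decreases, and it increases strictly off the axis wherever $\rho>0$. Hence every half-orbit that stays in the box converges to $a$ or $b$, and the only connecting orbit is a segment from $b$ to $a$. Along this segment $W^u(b)$ and $W^s(a)$ are transverse.

Choose disjoint closed disks $\DD_1,\dots,\DD_r,\DD'_1,\dots,\DD'_r$ in $\Int E_0$. In $\Int\DD_i$ choose disjoint disks $\Delta_{i,1}$ and $\Omega_i$, and in $\Int\Omega_i$ choose disjoint disks $\Delta_{i,2},\dots,\Delta_{i,n-1}$. For $1\leq j\leq n-1$ insert a plug of type $j$ in
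\[
\Delta_{i,j}\times[-5j,-5j+1],
\]
and call its zeros $a_{i,j}$ and $b_{i,j+1}$. The second index is the unstable dimension. These plugs form the $i$th \emph{tower}.

Over the disks $\DD'_i$ we make the mirror construction, in which both height and time are reversed. Let $\varphi_t$ be the resulting flow. Mirror objects are denoted by primes.

\subsection{Definition of the model}

Attach to $B$ a thin $1$-handle around each arc $W^u(a_{i,1})\cap\{y\geq-\ell\}$, lying over $\Int\Delta_{i,1}$ at negative heights. We obtain a handlebody $N$ with $\varphi_t(N)\subset\Int N$ for $t>0$. The hypersurface with boundary
\[
\Lambda_i=W^s(a_{i,1})\cup W^s(b_{i,2})\subset\{\xi=0\},
\]
defined by the flow, meets $N$ in a cocore of the $i$th handle. The group $F=\pi_1(N)$ is free on generators $s_1,\dots,s_r$ given by the handles. We call $s_i^{\pm1}$ the \emph{letters}.

Choose a cyclically reduced word $w$ that contains every reduced word of length two and whose first two letters are different. Let $\psi$ be the end of an isotopy, compactly supported in $\Int N$, that shrinks $\varphi_1(B)$ to a small ball, carries it once around the loop $w$, and leaves it in $\Int B$.

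For $2\leq j\leq n-1$ let $\tau_{i,j}$ be the end of a smooth isotopy with compact support in
\[
\begin{cases}
\bigl(\Int\DD_i\times(-7,-6)\bigr)\setminus N&\text{if }j=2,\\
\Int\Omega_i\times(-5j+3,-5j+4)&\text{if }j\geq3,
\end{cases}
\]
such that $\tau_{i,j}(W^u(b_{i,j}))$ meets $W^s(a_{i,j})$ transversely at some point of this set. This is possible because the set is connected and meets both manifolds, whose dimensions are complementary. Let $\tau$ be the product of all the $\tau_{i,j}$.

We choose $\tau_{i,2}$ last and in general position. Then the surface $\tau_{i,2}(W^u(b_{i,2}))$ is transverse, at heights in $(-7,-6)$, to the stable manifolds for $\tau\varphi_1$ of all the zeros of the lower plugs. Since these have codimension at least two, it meets them there in a countable set.

The model homeomorphism is
\[
f=\psi\,\tau\,\varphi_1\,(\tau')^{-1}(\psi')^{-1}\in\Homeo_0(M).
\]
Its inverse is $\psi'\tau'\varphi_{-1}\tau^{-1}\psi^{-1}$, so the construction is symmetric under time reversal. Put $O=M\setminus N'$. Then $f(\overline O)\subset O$, and $f=\psi\tau\varphi_1$ on $\overline O$ away from the mirror towers. For $2\leq j\leq n-1$ the map $f$ has a transverse heteroclinic orbit from $b_{i,j}$ to $a_{i,j}$. Notice that $\tau$ moves no point of integer height.

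\subsection{Attractors of the model}

A \emph{hill} is a ball $\{y\leq\varrho\}$, where $\varrho\geq-\ell$ is a continuous function on $S_-$ that equals $-\ell$ outside $E_0$. Let $Z_i$ be a hill with $\varrho\leq-8$ and with $\varrho=-\ell$ outside $\Omega_i$, whose interior contains the plugs of type $j\geq2$ of the $i$th tower and the supports of the isotopies defining $\tau_{i,j}$ for $j\geq3$. Put $Z=\bigcup_iZ_i$. The sets $B$, $N$, $N\cup Z_i$ and $N\cup Z$ are trapping regions of $f$. We denote their basins by
\[
\cB_0\subset\cB\subset\cC_i\subset\cC.
\]
Let $\cD\supset\cC$ be the basin of a hill that contains $\bigcup_i\DD_i\times[-\ell,0]$ in its interior and has $\varrho\leq1$, with $\varrho=-\ell$ over the disks $\DD'_i$. Its attractor is obtained from that of $\cC$ by adding the manifolds $W^u(b_{i,2})$.

For fixed $i$, order the fixed points in the plugs of $Z_i$ by
\[
a_{i,n-1}<b_{i,n}<a_{i,n-2}<b_{i,n-1}<\dots<a_{i,2}<b_{i,3}.
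\]
Connecting orbits go from larger points to smaller ones. Hence, for each point $q$ of the list, the attractor of $N$ together with the unstable manifolds of the points $\leq q$ is an attractor. Denote its basin by $\cA_q$, and the basin defined by the points $<q$ by $\cA_q^-$. These basins increase from $\cB$ to $\cC_i$.

Since $\cA_q\setminus\cA_q^-=W^s(q)$, the space $H_*(\cA_q,\cA_q^-)$ is one-dimensional and is generated by any small disk transverse to $W^s(q)$. Let $u_q\in H^*(\cA_q,\cA_q^-)$ be the dual class. The single connecting segment in each plug gives
\begin{equation}\label{eq:cancel}
\delta u_{a_{i,j}}=\pm u_{b_{i,j+1}}.
\end{equation}

From now on $h$ is a homeomorphism close to $f$, and the same symbols denote the continued basins and classes for $h$. By (C2), equation \eqref{eq:cancel} remains true. We shall impose finitely many conditions on $h$ through (C1) and (C2). They depend only on the model, and not on the basin pair under study.

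\section{A finite-dimensional representation of the free group}\label{sec:rep}

In this section we fix a basin pair of $h$ and exploit the motion of $B$ along $w$.

The restriction $h|_N$ is homotopic to the identity, so $\pi_1(\cB)=F$. Let $\widetilde{\cB}$ be the universal covering, $\widetilde N$ the preimage of $N$, and $\hat h$ the lift of $h$ that commutes with $F$. The basin $\cB_0$ is an increasing union of balls. Choose lifts $\widetilde B\subset\widetilde{\cB}_0$ of $B\subset\cB_0$. By the definition of $\psi$ we have $\hat h(\widetilde{\cB}_0)=w\widetilde{\cB}_0$.

Consider the $F$-module $\sM=\sH(\widetilde{\cB})$, and let $\sV$ be the image of $\sH(\widetilde{\cB}_0)$ in $\sM$. It is finite-dimensional by Lemma~\ref{lem:finite}.

\begin{definition}
We put $\sD=\bigcap_{g\in F}g\sV$ and $d=\dim\sD$. We denote by $d'$ the number defined in the same way by $h^{-1}$, the handlebody $N'$ and the dual basin pair.
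\end{definition}

\begin{proposition}\label{prop:tree}
If $g$ is a letter or $g=w^{-1}$, then $\sV\cap g\sV=\sD$.
\end{proposition}

\begin{proof}
Put $\sD_g=\sV\cap g\sV$ and $\theta=w^{-1}\hat h$. The map $\theta$ induces an automorphism of $\sM$ with $\theta(g\sV)=w^{-1}gw\sV$. In particular $\theta\sD=\sD$. Write $g_m=w^{-m}gw^m$. We claim that, for all large $m$,
\begin{equation}\label{eq:prefix}
\theta^m\sD_g\subset g'\sV\quad\text{for every prefix $g'$ of the reduced word $g_m$.}
\end{equation}
Indeed, an element of $\sD_g$ is represented by two homologous cycles, one in $\widetilde{\cB}_0$ and one in $g\widetilde{\cB}_0$. After applying $\theta^m$, they lie in $\widetilde B$ and $g_m\widetilde B$ and are homologous in $\widetilde N$. The space $\widetilde N$ is a thickening of the Cayley tree of $F$. If $g'$ is an intermediate vertex, one of the attaching disks of the $1$-handles on $g'\widetilde B$ separates the two cycles. Cutting the homology along this disk gives a representative in $g'\widetilde B$. Since $\sD_g$ is finite-dimensional, \eqref{eq:prefix} follows.

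Choose a letter $\lambda$ for which $\dim\sD_\lambda$ is largest. For $m\geq2$ the reduced word $\lambda_m$ begins with $w^{-1}$. Thus it contains $\mu^{-1}\nu$ for any two different letters $\mu$ and $\nu$. This occurrence gives three consecutive prefixes $g'\mu$, $g'$, $g'\nu$, and \eqref{eq:prefix} yields
\[
(g')^{-1}\theta^m\sD_\lambda\subset\sD_\mu\cap\sD_\nu.
\]
By maximality, $\sD_\mu=\sD_\nu$. Since $\mu^{-1}\sD_\mu=\sD_{\mu^{-1}}$, this common subspace is $F$-invariant, and hence equals $\sD$.

Finally, if $g=w^{-1}$, then $g_m=g$. Applying \eqref{eq:prefix} to the prefixes of length zero and one gives $\theta^m\sD_g\subset\sD$, and so $\sD_g=\sD$.
\end{proof}

Let $\Sigma=S_-\setminus\bigcup_i\Int\Delta_{i,1}$, which is simply connected because $n\geq4$. Consider the \emph{tube} $T=\Sigma\times[-\ell,-\ell+1]\subset\cB$, with lower end $T_0\subset B$ and upper end $T_1$. We lift it so that $T_0$ goes into $\widetilde B$.

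\begin{lemma}\label{lem:tube}
The image of the composition
\[
\sH(T,T_0\cup T_1)\xrightarrow{\ \partial\ }\sH(T_0)\longrightarrow\sM
\]
lies in $\sD$. In particular, the corresponding map to $\sH(\cB)$ has rank at most $d$.
\end{lemma}

\begin{proof}
The isotopy from the identity to $f$ slides $T_1$ down the tube onto $T_0$. Hence $\hat h$ takes the lift of $T_1$ into $\widetilde{\cB}_0$, and this lift lies in $w^{-1}\widetilde{\cB}_0$. The two ends of a relative cycle in the tube are homologous, so their class belongs to $\sV\cap w^{-1}\sV=\sD$.
\end{proof}

We now dualize this lemma. Let $T'=\Sigma'\times[\ell-1,\ell]$ be the mirror tube, and put
\[
\Theta=\bigcup_i\Int\Delta'_{i,1}\times(0,\ell),\qquad \Theta^+=\Theta\cup\{y>\ell-1\}.
\]
The set $\Theta^+$ is a contractible open neighborhood of $N'$.

\begin{lemma}\label{lem:dual}
Let $\sW\subset\sH(M,O)$ be a finite-dimensional subspace. For all large $m$, the classes of $h^m_*\sW$ that come from $\sH(\Theta^+,\Theta\setminus N')$ form a subspace of codimension at most $d'$.
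\end{lemma}

\begin{proof}
By excision and exactness, we must show that
\begin{equation}\label{eq:bdry}
\sH(M,O)\cong\sH(\Theta^+,\Theta^+\setminus N')\xrightarrow{\ \partial\ }\sH(\Theta^+\setminus N',\Theta\setminus N')
\end{equation}
has rank at most $d'$ on $h_*^m\sW$. The sets $J=M\setminus U_0$ and $J_0=M\setminus U$ are the attractors of the dual pair. For open sets $G'\subset G$, Poincar\'e--Alexander duality identifies $\sH(G,G')$ with the compactly supported \v Cech cohomology of $(G\setminus G')\cap(J\setminus J_0)$. Thus
\[
\sH(M,O)\cong\check H^*(J\cap N',J_0\cap N'),
\]
and $h_*$ becomes $(h^{-1})^*$. Moreover, $\Theta^+\setminus(N'\cup\Theta)$ is the tube $T'$ without its ends. Therefore \eqref{eq:bdry} becomes the restriction to the end $T'_0\subset N'$, followed by the coboundary $\delta$ into the cohomology of $T'$ relative to its ends.

Let $W\supset W_0$ be the interiors of trapping regions for $J\supset J_0$, and put $H=H_*(W\cap N',W_0\cap N')$. The classes of $\sW$ extend to a neighborhood of $(J\cap N',J_0\cap N')$. Hence, for some $m_0$, the classes of $(h^{-m_0})^*\sW$ are restrictions of singular classes of $(W\cap N',W_0\cap N')$, that is, of linear functionals on $H$.

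As in Lemma~\ref{lem:finite}, the endomorphism $h_*^{-1}$ of $H$ has finite rank. Its direct limit is the homology of the basin of $N'$ with coefficients in the dual pair. For large $m$ the kernel of $h_*^{-m}$ equals the kernel of the map from $H$ to this limit. Let $\partial'$ be the boundary map from the homology of $T'$ relative to its ends, with coefficients in $(W,W_0)$, to $H$. By Lemma~\ref{lem:tube} for the dual pair, $h_*^{-m}\partial'$ has rank at most $d'$. So does its transpose $\delta\,(h^{-m})^*$. Restricting to $(J,J_0)$ proves the lemma.
\end{proof}

Put $Q=\bigcup_i\DD_i\times[-\ell+1,\ell)$. This set is closed in $O$ and disjoint from $\Theta$.

\begin{corollary}\label{cor:dual}
Suppose that $\dim\sH(M)\leq\beta$, and let $\sW\subset\sH(O)$ be finite-dimensional. For all large $m$, the image of $h_*^m\sW$ in $\sH(O,O\setminus Q)$ has dimension at most $\beta+d'$.
\end{corollary}

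\begin{proof}
A subspace of codimension at most $\beta$ in $\sW$ dies in $\sH(M)$, so it is the boundary of a finite-dimensional subspace of $\sH(M,O)$. By Lemma~\ref{lem:dual}, a subspace of codimension at most $\beta+d'$ in $h_*^m\sW$ is represented in $\Theta\setminus N'\subset O\setminus Q$.
\end{proof}

\section{A fixed point theorem for attractors}\label{sec:count}

In this section we compare $d$ with the homology that the basin pair has in the towers. Up to Corollary~\ref{cor:vanish} we assume that
\begin{equation}\label{eq:hyp}
\dim\sH(M)\leq\beta\quad\text{and}\quad U\setminus U_0\text{ contains no fixed point of }h.
\end{equation}
Put
\[
e_i=\dim\sH(\cC_i,\cB),\qquad e_{i,j}=\dim\sH(\cA_{b_{i,j+1}},\cA^-_{a_{i,j}}).
\]

\subsection{An upper bound}

\begin{lemma}\label{lem:split}
We have $e_i=\sum_{j=2}^{n-1}e_{i,j}$, and $\sH(\cC,\cB)\to\sH(\cD,\cB)$ is injective.
\end{lemma}

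\begin{proof}
Let $(\cA,\cA^-)$ be either $(\cA_{b_{i,j+1}},\cA^-_{a_{i,j}})$ or $(\cD,\cC)$. By the exact sequence of the triple $(\cA,\cA^-,\cB)$, it suffices to prove that $\sH(\cA,\cB)\to\sH(\cA,\cA^-)$ is surjective.

We argue first with $f$ and its attractors $A\supset A^-$. In the first case let $\Pi=\Delta_{i,j}\times[-5j-1,-5j+2]$. In the second let $\Pi$ be the union of the boxes given by this formula with $j=1$. The attractor $A$ meets $\partial\Pi$ only in the bottom faces. These faces have integer height, so their orbits are never moved by $\tau$ and descend vertically until they enter $N$. Thus $A$ is the union of the compact sets
\[
A_1=A\cap\Pi,\qquad A_2=(A\setminus\Int\Pi)\cup(A\cap N),
\]
which satisfy $A^-\subset A_2\subset\cA^-$ and $A_1\cap A_2\subset\cB$.

Choose open neighborhoods $G$ of $A_1$ and $G'$ of $A_2$ with $\overline G\subset\cA$, $\overline{G'}\subset\cA^-$ and $\overline G\cap\overline{G'}\subset\cB$. By (C1) these inclusions persist for $h$, and Lemma~\ref{lem:finite} applies. The surjection that it provides factors through $\sH(\cA,\cB)$.
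\end{proof}

\begin{proposition}\label{prop:upper}
We have $\sum_ie_i\leq\beta+d+d'$.
\end{proposition}

\begin{proof}
The sets $\cC_i$ cover $\cC$, and any two of them meet in $\cB$. Hence $\sum_ie_i=\dim\sH(\cC,\cB)$. We bound the ranks of the two maps in the exact sequence
\[
\sH(\cC)\longrightarrow\sH(\cC,\cB)\xrightarrow{\ \partial\ }\sH(\cB).
\]
Every class in the middle is represented in $(N\cup Z,N)$. Cutting it over the disks $\Omega_i$ at heights $-\ell$ and $-\ell+1$, we see that its boundary is the lower end of a relative cycle in the tube. By Lemma~\ref{lem:tube}, $\partial$ has rank at most $d$.

For $f$, and hence for $h$, the set $\overline Q$ lies in $\cD$ and the frontier of $Q$ in $O$ lies in $\cB$. Therefore $S=Q\setminus\cB$ is closed in $O$, and $G=(O\cap\cB)\cup\Int Q$ is an open neighborhood of $S$ with $N\cup Z\subset G\subset\cD$. The natural map $\sH(N\cup Z)\to\sH(\cD,\cB)$ factors through
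\[
\sH(O,O\setminus Q)\longrightarrow\sH(O,O\setminus S)\cong\sH(G,G\setminus S).
\]
Choose a finite-dimensional subspace of $\sH(N\cup Z)$ that maps onto $\sH(\cC)$. Its images under the iterates of $h$ have the same property. By Corollary~\ref{cor:dual}, the map $\sH(\cC)\to\sH(\cD,\cB)$ has rank at most $\beta+d'$. By Lemma~\ref{lem:split}, so does $\sH(\cC)\to\sH(\cC,\cB)$.
\end{proof}

\subsection{A lower bound}

For the next two lemmas we fix $i$ and write $a_j$ and $b_j$ for $a_{i,j}$ and $b_{i,j}$.

We need a space in which only one lift of the tower is added to $\widetilde{\cB}$. The basin $\cC_i$ also has fundamental group $F$, and $\hat h$ extends to its universal covering. Let $\widetilde Z_i$ be the lift of $Z_i$ that contains $\widetilde B$. The flow and the isotopy defining $\tau$ map $Z_i$ into itself, and the isotopy defining $\psi$ is supported in $N$. Hence $\hat h$ maps $\widetilde N\cup\widetilde Z_i$ into its interior. Consider the open set
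\[
X=\bigcup_{m\geq0}\hat h^{-m}(\widetilde N\cup\widetilde Z_i).
\]
It contains $\widetilde{\cB}$, and $X\setminus\widetilde{\cB}$ projects homeomorphically onto $\cC_i\setminus\cB$. By excision, any pair of basins between $\cB$ and $\cC_i$ has the same groups $\sH$ as its preimage in $X$. In particular $\dim\sH(X,\widetilde{\cB})=e_i$, and so
\begin{equation}\label{eq:kernel}
\dim\ker\bigl(\sM\to\sH(X)\bigr)\leq e_i.
\end{equation}
For the same reason, the cap product with $u_q$, computed in $X$, defines a map $\sH(\cA_q,\cA_q^-)\to\sH(X)$. We denote its image by $I(q)$.

\begin{lemma}\label{lem:climb}
We have $\dim I(a_2)\leq e_i$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split}, it suffices to prove the following three statements:
\begin{enumerate}
\item[(a)] $\dim I(a_j)\leq\dim I(b_{j+1})+e_{i,j}$ for $2\leq j\leq n-1$;
\item[(b)] $I(b_j)\subset I(a_j)$ for $3\leq j\leq n-1$;
\item[(c)] $I(b_n)=0$.
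\end{enumerate}

(a) The cokernel of $\partial\colon\sH(\cA_{b_{j+1}},\cA_{a_j})\to\sH(\cA_{a_j},\cA^-_{a_j})$ has dimension at most $e_{i,j}$. By \eqref{eq:leibniz} and \eqref{eq:cancel}, the cap product with $u_{a_j}$ takes the image of $\partial$ into $I(b_{j+1})$.

(b) Take a small box $P=D^j\times D^{n-j}\subset Z_i$ around $b_j$ in which $f$ is linear, with unstable factor $D^j$. The attractor of $f$ with basin $\cA_{b_j}$ meets $P$ in $D^j\times\{0\}$. Let $P^-$ be the part of $P$ where the unstable coordinate has norm at least $1/3$. Cut this attractor along the sphere of radius $1/2$ in $D^j\times\{0\}$, and apply Lemma~\ref{lem:finite} to small neighborhoods of the two pieces. We find that $\sH(P,P^-)\to\sH(\cA_{b_j},\cA^-_{b_j})$ is surjective for $h$ close to $f$.

There is a point of the transverse heteroclinic orbit from $b_j$ to $a_j$ in $D^j\times\{0\}$, outside $P^-$. Take a small disk $C_0\subset D^j$ around it and put $C=C_0\times D^{n-j}$ and $C^-=\partial C_0\times D^{n-j}$. If $P$ is chosen thin enough in the stable direction, then $(C,C^-)\subset(\cA_{a_j},\cA^-_{a_j})$ and $u_{a_j}$ restricts to a generator of $H^j(C,C^-)$. These properties persist for $h$.

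A class $e\in\sH(P,P^-)$ gives, by cutting, a class $e_C\in\sH(C,C^-)$. Up to sign, both $u_{b_j}\cap e$ and $u_{a_j}\cap e_C$ are the intersection of $e$ with a disk $\{\mathrm{pt}\}\times D^{n-j}$. So they agree up to sign in $\sH(P)$. Since $P$ lifts to $X$, this proves (b).

(c) The point $b_n$ is a source of $f$. By Brouwer's theorem, $h$ has a fixed point $z$ in a small ball around it. This point is not in the attractor of $\cA^-_{b_n}$, so it is not in that basin. The class $u_{b_n}$ is the restriction of a generator of $H^n(\cA_{b_n},\cA_{b_n}\setminus\{z\})$. Hence the cap product with it factors through $\sH(X,X\setminus\{\tilde z\})$, where $\tilde z$ is the lift of $z$ to $X$. This group is zero because $z\notin U\setminus U_0$.
\end{proof}

The augmentation ideal of the group algebra of $F$ is free on the elements $s_i-1$. Thus there is an exact sequence
\[
0\longrightarrow\sC(\widetilde{\cB})^r\longrightarrow\sC(\widetilde{\cB})\longrightarrow\sC(\cB)\longrightarrow0,
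\]
whose first map is $(z_i)\mapsto\sum_i(s_i-1)z_i$. Let
\[
\kappa=(\kappa_1,\dots,\kappa_r)\colon\sH(\cB)\longrightarrow\sM^r
\]
be its connecting homomorphism. The image of $\kappa$ is the kernel of $\sM^r\to\sM$. Since $\sD$ is $F$-invariant, it contains the kernel of $\sD^r\to\sD$. Therefore
\begin{equation}\label{eq:rank}
\operatorname{rank}\kappa\geq(r-1)d.
\end{equation}
If $c$ is a cycle in $N$, we can cut it along the cocores and lift it to a fundamental domain. This shows that $\kappa_i(c)$ is, up to sign, a fixed lift of the intersection of $c$ with the $i$th cocore.

\begin{lemma}\label{lem:start}
The values of $\kappa_i$ on the kernel of $\sH(N)\to\sH(O,O\setminus Q)$ form a space of dimension at most $2e_i$.
\end{lemma}

\begin{proof}
We shall bend $\Lambda_i$ so that its boundary runs along the stable manifold of $a_2$. The flow extends the linear coordinates at $b_2$ to coordinates $(\zeta,\eta)\in\R^2\times\R^{n-2}$ near $W^s(b_2)\cap\overline O$. In them $\varphi_t(\zeta,\eta)=(e^t\zeta,e^{-t}\eta)$, and $\Lambda_i$ is given by $\zeta\in[0,\infty)\times\{0\}$.

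In the local unstable manifold $\{\eta=0\}$ choose a point $q$ of the transverse heteroclinic orbit from $b_2$ to $a_2$. All but countably many points of this surface belong to the basin $\cB$ of $f$. Hence there is an arc $\alpha$ in it that runs from the positive axis to $q$, avoids the origin, meets the positive axis only at its initial point $\alpha_0$, and lies in $\cB$ except for $q$. Let $C_0$ be a small disk around $q$.

For a large integer $t$, remove from $\Lambda_i\cap O$ the strip between $\zeta=0$ and $\zeta=e^{-t}\alpha_0$, and replace it by the strip $\{\zeta\in e^{-t}\alpha\}\cap O$. We obtain a simply connected hypersurface $\Lambda\subset\Int Q$, closed in $O$, that meets $N$ in the $i$th cocore. Its boundary is the central disk of the box $C=\{\zeta\in e^{-t}C_0\}\cap O$. Let $C^-$ be the part of $C$ over $e^{-t}\partial C_0$.

As $t\to\infty$, the map $f^t$ takes the new strip and $C$ into arbitrarily thin neighborhoods of $\alpha$ and $C_0$. So for small $C_0$ and large $t$ the following conditions hold for $f$, and hence for $h$:
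\begin{itemize}
\item the closure of $\Lambda\setminus C$ lies in $\cB$;
\item $(\overline C,\overline{C^-})\subset(\cA_{a_2},\cA^-_{a_2})$, and $u_{a_2}$ restricts to a generator of $H^2(C,C^-)$;
\item some iterate of $\overline C$ lies in $\Int Z_i$.
\end{itemize}
Lift a thin simply connected neighborhood of $\Lambda\cup C$ to the universal covering of $\cC_i$. By the third condition we can choose the lift so that $C$ goes into $X$. By the first, the rest goes into $\widetilde{\cB}\subset X$.

Let $c$ be a cycle in $N$ whose class dies in $\sH(O,O\setminus Q)$. There is a chain $e$ in $O$ such that $\partial e-c$ lies outside $Q$. Cutting $e$ gives a class $e_C\in\sH(C,C^-)$. The intersection of $e$ with $\Lambda$ is a homology, up to sign, between the intersection of $c$ with $\Lambda$ and the intersection of $e$ with $\partial\Lambda$. Using our lift we obtain
\[
g\,\kappa_i(c)=\pm\,u_{a_2}\cap e_C\in I(a_2)\quad\text{in }\sH(X),
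\]
where $g\in F$ does not depend on $c$. The result follows from \eqref{eq:kernel} and Lemma~\ref{lem:climb}.
\end{proof}

\begin{proposition}\label{prop:lower}
We have $(r-1)d\leq2\sum_ie_i+\beta+d'$.
\end{proposition}

\begin{proof}
Choose a finite-dimensional subspace $\sW\subset\sH(N)$ that maps onto $\sH(\cB)$, and replace it by $h_*^m\sW$ for a large $m$. By Corollary~\ref{cor:dual}, a subspace of codimension at most $\beta+d'$ in $\sW$ dies in $\sH(O,O\setminus Q)$. By Lemma~\ref{lem:start}, $\kappa$ has rank at most $2\sum_ie_i$ on this subspace. Now use \eqref{eq:rank}.
\end{proof}

\subsection{The fixed point theorem}

\begin{corollary}\label{cor:vanish}
Let $K$ be an attractor of $h$ with basin $U$. Suppose that $K$ has no fixed points and that $\dim\check H^*(K)\leq\beta$. Then $d=d'=0$ for the basin pair $(U,\emptyset)$.
\end{corollary}

\begin{proof}
Every fixed point in $U$ belongs to $K$. Moreover, $H_*(U)$ and $H_*(M,M\setminus K)$ have the same dimension as $\check H^*(K)$, by \cite{RS} and by duality. Thus both $(U,\emptyset)$ and its dual $(M,M\setminus K)$ satisfy \eqref{eq:hyp}. Propositions~\ref{prop:upper} and~\ref{prop:lower}, together with their mirror versions, give
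\[
(r-3)d\leq3\beta+3d',\qquad(r-3)d'\leq3\beta+3d.
\]
Adding them, we get $(r-6)(d+d')\leq6\beta$. Since $r-6=6\beta+1$, it follows that $d+d'=0$.
\end{proof}

\begin{theorem}\label{thm:fixed}
Suppose that $M$ is simply connected and is not homeomorphic to a sphere, and let $\sigma\in H_k(M;\mathbb Z_p)$ be the non-zero class chosen in Section~\ref{sec:model}. For every $\beta$ there is a non-empty open set of homeomorphisms $h\in\Homeo_0(M)$ with the following property. If $K$ is an attractor of $h$ with $\dim\check H^*(K)\leq\beta$, and its basin $U$ carries a class $c\in H_{n-k}(U)$ with $c\cdot\sigma\neq0$, then $K$ contains a fixed point.
\end{theorem}

\begin{proof}
Let $h$ be close to the model $f$. Suppose that $\dim\check H^*(K)\leq\beta$ and that $K$ has no fixed points. By Corollary~\ref{cor:vanish}, $d=d'=0$ for $(U,\emptyset)$. We show that $c\cdot\sigma=0$ for every $c\in H_{n-k}(U)$.

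Let $R$ be the interior of a hill with $\varrho=\ell+1$ over all the disks $\DD_i$ and $\DD'_i$. Then $\Theta\subset R$. Since $S_-\setminus E_0$ is acyclic and $k\geq2$, the sphere $\Gamma$ bounds a chain $\Xi$ in it. Put $\Gamma^+=(\Gamma\times[-\ell,\infty))\cup\{x_+\}$. The class $\sigma$ is represented by the cycle
\[
\Gamma^+\cup(\Xi\times\{-\ell\}),
\]
which is disjoint from $R$. Intersection with this cycle is therefore defined on $H_{n-k}(M,R)$.

We may replace $c$ by $h^m_*c$, because $h$ is homotopic to the identity. Since $d'=0$, Lemma~\ref{lem:dual} then allows us to represent $c$ by $c_1+c_2$, where $c_1$ is a chain in $U\cap\Theta^+$, $c_2$ is a chain in $U\cap O$, and their boundaries lie in $\Theta\setminus N'$. As $n-k\geq2$, we have $H_{n-k}(\Theta^+,\Theta)=0$. So $c_1$ contributes nothing to $c\cdot\sigma$.

The isotopies that define $f$ map the pair $(O,O\cap R)$ into itself, and $f$ maps the closures of these two sets into the sets themselves. Hence $h$ maps this pair into itself and is homotopic to the identity on it. We may therefore replace $c_2$ by any forward iterate. The compact set $\Gamma^+$ lies in the basin of $N'$ for $h^{-1}$, so we may assume that $c_2$ misses $\Gamma^+$. Then $c\cdot\sigma$ is the intersection number of $c_2$ with $\Xi\times\{-\ell\}$.

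Intersect $c_2$ with $\Xi\times[-\ell,-\ell+1]$. This chain misses $\partial c_2\subset R$, and its lateral boundary lies in $\Gamma^+$. The result is a relative $1$-cycle of $(U\cap T,U\cap(T_0\cup T_1))$ whose lower end has augmentation $\pm\,c\cdot\sigma$. By Lemma~\ref{lem:tube}, this lower end represents an element of $\sD=0$. Since $U_0=\emptyset$, the augmentation factors through $\sM$. Hence $c\cdot\sigma=0$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Even-dimensional spheres have the Rokhlin property by \cite[Theorem~3.4]{GW}. For every other $M$ we exhibit the two open sets in the statement. A dense conjugacy class would have to meet both of them.

Suppose that $M$ is an odd-dimensional sphere. The homeomorphisms close to the antipodal map have no fixed points, whereas those that map a given ball into its interior have one.

Suppose that $n\geq2$ and $M$ is not simply connected. Recall that two fixed points of $h$ are \emph{Nielsen equivalent} if they are joined by a path $\gamma$ homotopic to $h\circ\gamma$ relative to its ends. This relation is preserved by conjugacy. If $h$ is close to the identity, all its fixed points are equivalent. On the other hand, take disjoint coordinate balls $B_1$ and $B_2$, and an isotopy that shrinks $B_1$ inside itself and carries $B_2$ around an essential loop into its own interior. A homeomorphism $h$ close to the end of this isotopy has fixed points $z_1\in B_1$ and $z_2\in B_2$. It has a lift to the universal covering that fixes every lift of $z_1$ and no lift of $z_2$. So $z_1$ and $z_2$ are not equivalent.

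Finally, suppose that $M$ is simply connected and is not a sphere. Then $n\geq4$. Take $g$ and $L$ from Proposition~\ref{prop:free}, and put $\beta=\dim H_*(L;\mathbb Z_p)$, with $p$ as in Section~\ref{sec:model}. For every homeomorphism close to $g$, the set $L$ is a trapping region without fixed points. Its attractor $K$ satisfies $\dim\check H^*(K)\leq\beta$, because $\check H^*(K)$ is a direct limit of copies of $H^*(L)$. Its basin $U$ contains $L$, so $H_{n-k}(U)\to H_{n-k}(M)$ is surjective.

The existence of an attractor with these three properties is invariant under conjugacy. By Poincar\'e duality, the basin of such an attractor carries a class $c$ with $c\cdot\sigma\neq0$. Therefore no homeomorphism close to $g$ is conjugate to one in the open set given by Theorem~\ref{thm:fixed} for this $\beta$. \qed

\begin{thebibliography}{99}

\bibitem{AHK} E. Akin, M. Hurley and J. A. Kennedy, \emph{Dynamics of topologically generic homeomorphisms}, Mem. Amer. Math. Soc. 164 (2003), no. 783.

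\bibitem{BHMMW} J. Bowden, S. Hensel, K. Mann, E. Militon and R. Webb, \emph{Rotation sets and actions on curves}, Adv. Math. 408 (2022).

\bibitem{Co} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conference Series in Mathematics 38, Amer. Math. Soc., 1978.

\bibitem{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem{FR} J. Franks and D. Richeson, \emph{Shift equivalence and the Conley index}, Trans. Amer. Math. Soc. 352 (2000), 3305--3322.

\bibitem{Fr} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

\bibitem{FQ} M. H. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{GW} E. Glasner and B. Weiss, \emph{The topological Rohlin property and topological entropy}, Amer. J. Math. 123 (2001), 1055--1070.

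\bibitem{GW2} E. Glasner and B. Weiss, \emph{Topological groups with Rokhlin properties}, Colloq. Math. 110 (2008), 51--80.

\bibitem{KR} A. S. Kechris and C. Rosendal, \emph{Turbulence, amalgamation, and generic automorphisms of homogeneous structures}, Proc. Lond. Math. Soc. 94 (2007), 302--350.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton University Press, 1977.

\bibitem{LV} J. Lanier and N. G. Vlamis, \emph{Homeomorphism groups of 2-manifolds with the virtual Rokhlin property}, arXiv:2308.13138.

\bibitem{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Mathematics Monographs 3, Amer. Math. Soc., 2007.

\bibitem{Ne} M. H. A. Newman, \emph{The engulfing theorem for topological manifolds}, Ann. of Math. 84 (1966), 555--571.

\bibitem{RS} F. R. Ruiz del Portal and J. J. S\'anchez-Gabites, \emph{\v Cech cohomology of attractors of discrete dynamical systems}, J. Differential Equations 257 (2014), 2826--2845.

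\bibitem{V} N. G. Vlamis, \emph{Homeomorphism groups of self-similar 2-manifolds}, arXiv:2306.08619.

\bibitem{Wa} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971), 597--604.

\end{thebibliography}

\end{document}
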